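\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\newcommand{\ra}{\rightarrow}
\newcommand{\sur}{\twoheadrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\BA}{\mathbb A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\hh}{\operatorname{ht}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{center}
{\Large \bf A question of Murthy: Local complete intersection surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
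\end{center}

\section{Introduction}
Let $A$ be a commutative Noetherian ring and let $I\subset A$ be a local
complete intersection ideal of height $n$. One says that $I$ is a
\emph{set-theoretic complete intersection} if
$\sqrt I=\sqrt{(f_1,\cdots,f_n)}$ for some $f_1,\cdots,f_n\in A$. This asks
for much less than $n$ generators of $I$. For instance, the ideal of a smooth
curve in $\BA^3$ with non-trivial canonical bundle needs three generators,
and yet two equations suffice to cut out the curve. The following question
goes back to Murthy \cite{mu1} (see \cite{mz} for a recent account).

\begin{question}\label{open}
Let $k$ be a field. Is every local complete intersection ideal of
$k[X_1,\cdots,X_N]$ a set-theoretic complete intersection?
\end{question}

For curves the answer is affirmative, by Ferrand and Szpiro \cite{f,sz} when
$N=3$ and by Mohan Kumar \cite{mk} for all $N$. Boraty\'nski \cite{bo}
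answered the question in any dimension when $I/I^2$ is free.

The next case is that of surfaces over an algebraically closed field.
Bloch, Murthy and Szpiro \cite{bms} obtained affirmative answers under
hypotheses on the zero cycles of the surface. Over $\ol{\mathbb F}_p$,
where these cycles give no obstruction, Das \cite{d} proved the result for all
local complete intersection surfaces (see also \cite{mz}). Lyubeznik
\cite{l1,l2} treated surfaces in positive characteristic when $N\geq 6$.
To our knowledge, the question has remained open for smooth complex surfaces
in $\BA^N$, for each $N\geq 4$. We settle it for all surfaces, with no
restriction on the zero cycles, on $N$ or on the characteristic (see
Theorem \ref{main} below).

\begin{theorem}\label{intro}
Let $k$ be an algebraically closed field and let
$I\subset k[X_1,\cdots,X_N]$ be a local complete intersection ideal of height
$N-2$. Then $I$ is a set-theoretic complete intersection. In particular,
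every smooth closed surface in $\BA^N_k$ is the set of common zeros of
$N-2$ polynomials.
\end{theorem}

In view of Boraty\'nski's theorem, the task is to find a local complete
intersection ideal $J$ with $\sqrt J=\sqrt I$ and $J/J^2$ free. The classical
tool is Ferrand's construction, which thickens $I$ along a surjection
$\sigma$ from $I/I^2$ to an invertible module. On a surface it meets two
difficulties. In height $2$, the map $\sigma$ that one needs will in general
vanish at finitely many points. In height at least $3$, surjections exist,
but they change the class of $I/I^2$ in $K_0$ only by classes of line bundles,
and these need not generate $K_0$. We remove both difficulties by extending
the construction to maps $\sigma$ \emph{with zeros}
(Proposition \ref{thick}). The zero cycle of $\sigma$ then enters the class
of the new conormal module, and it can be chosen to cancel the obstruction.

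Our strategy is taken from the work of Das and Keshari \cite{dk} on a question
of Nori. They use a moving lemma to put an obstruction on an auxiliary ideal of
the right height. They then remove that ideal by constructing a homotopy over
$A[T]$ and substituting for $T$ an element of $A$ which satisfies suitable
congruences \cite[3.1, 3.2]{dk}. (This form of the ``subtraction'' argument
goes back to \cite{mrs,brs}.) We do the same, but keep track only of radicals.
The homotopy that we need is not supplied by their results, and its
construction in Section 3 is the main new step. In characteristic $p$ it comes
from the Frobenius map, whose use in this subject is familiar from
\cite{cn,l2}. In characteristic zero it comes from a pencil of plane cubics with
a single base point. Section 4 contains the patching argument, and the
theorem is proved in Section 5.

\section{Preliminaries}
Rings are commutative and Noetherian, and projective modules are finitely
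generated of constant rank. {\bf Throughout, $k$ is an algebraically closed
field.} For a linear map $\varphi:P\ra A$, we write $V(\varphi)$ for the closed
subset of $\Spec A$ defined by the ideal $\varphi(P)$. If $M$ has rank one,
$M^r$ stands for $M^{\otimes r}$.

In the following statement, (i) is due to Serre \cite{se}, and (ii) follows from
the cancellation theorems of Bass \cite{ba} and Suslin \cite{su2} (see also
\cite{ms}).

\begin{theorem}\label{stable}
Let $R$ be a ring and let $P,P'$ be projective $R$-modules of rank $n$.

(i) If $n>\dim R$, then $P$ has a free direct summand of rank one.

(ii) If $R$ is an affine $k$-algebra, $n\geq \dim R$ and $[P]=[P']$ in
$K_0(R)$, then $P\simeq P'$.
\end{theorem}

We need the moving lemma in the following form \cite[3.1]{dk}. The unit
ideal, whose height is infinite, is allowed for both $\fa$ and $\fa'$.

\begin{lemma}\label{moving} (Moving lemma)
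Let $\fa,K$ be ideals of a ring $R$ and let $P$ be a projective $R$-module
whose rank $n$ exceeds both $\dim R/\fa$ and $\dim R/K$. Then any surjection
$P\sur\fa/\fa^2$ lifts to a surjection $P\sur \fa\cap\fa'$, where
$\hh\fa'\geq n$ and $\fa'+(\fa^2\cap K)=R$.
\end{lemma}

The next result is Boraty\'nski's \cite{bo} (see also \cite[2.2]{mu2}).

\begin{theorem}\label{bor}
Let $J$ be a local complete intersection ideal of height $n$ in a ring $A$,
with $J/J^2$ free. Then some projective $A$-module of rank $n$ maps onto an
ideal with the same radical as $J$.
\end{theorem}

We close this section with some standard facts on zero cycles (compare
\cite{mu2}). Since our surfaces may be singular and reducible, we include
proofs. Let $R$ be a reduced affine $k$-algebra of dimension at most $2$. Let
$SK_0(R)\subset K_0(R)$ be the subgroup of elements of rank zero and trivial
determinant. By Theorem \ref{stable}(i), each element of $SK_0(R)$ has the form
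$2-[E]$, where $E$ is projective of rank $2$ with trivial determinant.

Call an ideal $\fa\subset R$ \emph{good} if $V(\fa)$ is a finite, possibly empty,
set of maximal ideals $\fm$ such that $R_\fm$ is regular of dimension $2$. Then
$R/\fa$ has finite projective dimension, and
$[R/\fa]=\sum_\fm {\rm length}(R_\fm/\fa R_\fm)\,[R/\fm]$ in $K_0(R)$.

\begin{lemma}\label{cycles}
Let $R$ be as above.

(i) Let $E$ and $M$ be projective $R$-modules of ranks $2$ and $1$. Then there is
a surjection $E\sur\fa M$ with $\fa$ good, and
$[R/\fa]=[M]+[\det E\otimes M^{-1}]-[E]$.

(ii) If $l$ is an integer which is invertible in $k$, then
$SK_0(R)=l\,SK_0(R)$.

(iii) If $L$ is projective of rank one, then $([L]-1)^3=0$ in $K_0(R)$.
\end{lemma}

\begin{proof}
(i) Let $K$ define the union of the singular locus of $\Spec R$ and its
components of dimension less than $2$. Then $\dim R/K\leq 1$. Apply Lemma
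\ref{moving} to $E\otimes M^{-1}$, the unit ideal and $K$. This gives a
surjection $E\sur \fa M$ with $\fa$ good. The formula follows from the exact
Koszul complex
$$0\ra \det E\otimes M^{-1}\ra E\ra M\ra M/\fa M\ra 0,$$
since $M/\fa M\simeq R/\fa$.

(ii) By (i) with $M=R$, it is enough to show that $[R/\fm]\in l\,SK_0(R)$ for a
good maximal ideal $\fm$. By prime avoidance, there is a non-zerodivisor
$h\in\fm\setminus\fm^2$. Put $C=R/(h)$. Then $\dim C=1$ and $\fm C$ is an
invertible ideal. The Kummer sequence embeds $\Pic(C)/l\Pic(C)$ in
$H^2_{et}(\Spec C,\mu_l)$, which is zero since $\Spec C$ is an affine curve over
$k$. Hence $\fm C\simeq L^l$ for some invertible $C$-module $L$. By Theorem
\ref{stable}(i),
$$[C/\fm C]=1-[L^l]=l(1-[L])\quad\mbox{in } K_0(C).$$
Let $i_*:K_0(C)\ra K_0(R)$ be the restriction of scalars. Any invertible
$C$-module has a resolution $0\ra P_1\ra P_0$ by projective $R$-modules of equal
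rank. The module $\det P_1\otimes(\det P_0)^{-1}$ is isomorphic to its zeroth
Fitting ideal, which is $hR\simeq R$. Therefore $i_*(1-[L])\in SK_0(R)$, and
$[R/\fm]=l\,i_*(1-[L])$.

(iii) By Theorem \ref{stable}(i), there is a surjection
$L\oplus L\oplus L\sur R$. Its Koszul complex is exact.
\end{proof}

\section{A homotopy over $SL_2$}
{\bf From now on, $q=3$ if $k$ has characteristic zero, $q=p$ if $k$ has
characteristic $p>0$, and $m=q^2$.} Pairs of polynomials are treated as columns
when matrices act on them.

\begin{definition}
Let $D$ be a ring. A pair $H=(H_1,H_2)$ of elements of $D[X_1,X_2]$ is
\emph{punctual} over $D$ if $H_1,H_2$ have no constant term and
$X_1,X_2\in\sqrt{(H_1,H_2)}$.
\end{definition}

The second condition says that, after any homomorphism from $D$ to a field, the
origin is the only common zero of $H_1$ and $H_2$. Punctual pairs remain punctual
under base change, under multiplication by $SL_2(D[X_1,X_2])$, and under
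$D$-automorphisms of $D[X_1,X_2]$ which preserve the ideal $(X_1,X_2)$.

Let $\Lambda=k[s,t,s',t']/(ss'+tt'-1)$ be the coordinate ring of $SL_2$, and put
$$\xi=s'X_1+t'X_2,\qquad \eta=sX_2-tX_1.$$
Then $X_1=s\xi-t'\eta$ and $X_2=t\xi+s'\eta$, so
$\Lambda[X_1,X_2]=\Lambda[\xi,\eta]$. The pair $(\xi^m,\eta)$ defines the
$m$-fold point on the line spanned by $(s,t)$. The theorem below deforms it to a
pair which still makes sense at $s=t=0$.

\begin{theorem}\label{homotopy}
There exist a punctual pair $\Phi$ over $k[s,t]$, a punctual pair $H(T)$ over
$\Lambda[T]$, and a matrix $\Theta\in SL_2(\Lambda)$ with second row
$(-t^q,s^q)$, such that
$$H(0)=\Theta\,\Phi\qquad\mbox{and}\qquad H(1)=(\xi^m,\eta).$$
\end{theorem}

We need two lemmas about the cubic forms
$$f=yz^2-x^2z-xy^2,\qquad g=x^3+y^3-xyz.$$
These satisfy
\begin{equation}\label{quintic}
z^2g+(xz-y^2)f=xy^4 .
\end{equation}
Hence, over any field,
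\begin{equation}\label{base}
f(x,y,z)=g(x,y,z)=0\quad\mbox{if and only if}\quad x=y=0 .
\end{equation}
Indeed, if $f=g=0$, then (\ref{quintic}) gives $xy=0$, and then $g=0$ gives
$x=y=0$. Pencils of cubics with a single base point are classical. What we use is
a family of lines, each meeting some member of the pencil in only one point, in
which one line occurs twice.

\begin{lemma}\label{cubes}
Suppose $k$ has characteristic zero. In $k[U,U^{-1}]$ put
$$a^*=2U-2-U^{-1},\quad b^*=2U-U^2,\quad \lambda^*=-U^{-1}-U^{-2},\quad
\kappa^*=U-1-U^{-1}.$$

(i) The substitution $z=a^*x+b^*y$ turns $g+\lambda^*(f+a^*g)$ into
$(x-\kappa^*y)^3$.

(ii) Modulo $\chi(U)=2U^2-4U-1$, we have $a^*\equiv 2$, $b^*\equiv-1/2$ and
$\kappa^*\equiv 3-U$.
\end{lemma}

\begin{proof}
We drop the stars. After the substitution,
$$g=x^3-ax^2y-bxy^2+y^3,\qquad f+ag=-bx^2y+(ab-1)xy^2+(a+b^2)y^3 .$$
We have $\lambda b=U-1-2U^{-1}$, $\;ab-1=-2U^3+6U^2-3U-3$, and
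$U(a+b^2)=U^5-4U^4+4U^3+2U^2-2U-1$. Since $U\kappa=U^2-U-1$, it follows that
\begin{align*}
a+\lambda b&=3\kappa,\\
U^2\big(\lambda(ab-1)-b\big)&=3(U^4-2U^3-U^2+2U+1)=3(U\kappa)^2,\\
U^3\big(1+\lambda(a+b^2)\big)&=-(U^6-3U^5+5U^3-3U-1)=-(U\kappa)^3 .
\end{align*}
This proves (i). For (ii), note that $a=2+\chi/U$, $\;b=-(1+\chi)/2$ and
$\kappa=a+1-U$.
\end{proof}

By a \emph{shear} we mean an automorphism of the plane of the form
$(x,y)\mapsto(x+h(y),y)$ or $(x,y)\mapsto(x,y+h(x))$, where $h$ is a polynomial
with $h(0)=0$. Call a pair $G$ of elements of $k[x,y]$ \emph{straight} if
$C\cdot(G\circ\phi)=(x^m,y)$ for some $C\in SL_2(k[x,y])$ and some composite
$\phi$ of shears.

\begin{lemma}\label{straight}
Suppose $k$ has characteristic zero and $c\in k^*$. Then the pair
$(c\,g(x,y,1),\,f(x,y,1))$ is straight.
\end{lemma}

\begin{proof}
For a pair $G$ in $k[x,y]$ whose only common zero is the origin, let $\rho_G(h)$
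be the Grothendieck residue of $h\,dx\wedge dy/(G_1G_2)$ at the origin. We use the
following properties (see \cite[Chapter 5]{gh}, or \cite{ku} for an algebraic
treatment).
\begin{itemize}
\item The residue is invariant under changes of coordinates.
\item $(G_1,G_2)$ is the largest ideal on which $\rho_G$ vanishes.
\item If $G''=CG'$ for two such pairs, then
$\rho_{G'}(h)=\rho_{G''}(h\det C)$.
\end{itemize}

By (\ref{quintic}), we may replace the given pair by
$G=(cxy^4,\,y-x^2-xy^2)$. At the origin, the curve $G_2=0$ is given by a power
series $y(x)=x^2+x^5+\cdots$ in $x^2k[[x^3]]$. Therefore
$$\rho_G(h)=\Res_{x=0}\,h(x,y(x))\,\omega,\qquad
\omega=\frac{dx}{cx\,y(x)^4\,(1-2x\,y(x))}\in x^{-9}k[[x^3]]\,dx .$$
The form $\omega$ has a pole of order exactly $9$ and no term in $dx/x$. So it has
a primitive with a pole of order $8$, which we may write as $-\tau^{-8}/8$ for a
uniformizer $\tau$ of $k[[x]]$. Thus $\omega=d\tau/\tau^9$.

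Modulo $\tau^9$, each of $x$ and $\tau$ is a polynomial in the other. Hence three
shears carry the arc $(x,y(x))$, modulo $\tau^9$, successively to $(x,\tau)$,
$(\tau,\tau)$ and $(\tau,0)$. Let $\phi$ be the inverse of their composite, and put
$G'=G\circ\phi$ and $G''=(x^9,y)$. Shears have Jacobian $1$, so
$$\rho_{G'}(h)=\rho_G(h\circ\phi^{-1})=\Res_{\tau=0}\,h(\tau,0)\,d\tau/\tau^9
=\rho_{G''}(h).$$
It follows that $G'$ and $G''$ generate the same ideal, and that if we write
$G''=CG'$, then $\det C-1\in (G''_1,G''_2)$. Adding $v_i(G'_2,-G'_1)$ to the $i$th
row of $C$, for $i=1,2$, preserves the equation $G''=CG'$ and adds
$v_1G''_2-v_2G''_1$ to $\det C$. So we can arrange that $\det C=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{homotopy}]
As $SL_2(k)$ is generated by elementary matrices, any two of its elements are the
values at $0$ and $1$ of an element of $SL_2(k[T])$. We use this freely.

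It is enough to prove the theorem with the last equation replaced by
$H(1)=G(\xi,\eta)$ for a straight pair $G$. To see this, let
$C\cdot (G\circ\phi)=(x^m,y)$. Let $\phi_T$ be obtained from $\phi$ by replacing
$h$ with $Th$ in each shear. Put $C_T=C(Tx,Ty)C(0,0)^{-1}\epsilon(T)$, where
$\epsilon\in SL_2(k[T])$, $\epsilon(0)=1$ and $\epsilon(1)=C(0,0)$. Using
$\xi,\eta$ as coordinates, we replace $H(T)$ by $C_T\cdot(H(T)\circ\phi_T)$. This
pair is punctual, is unchanged at $T=0$, and equals $(\xi^m,\eta)$ at $T=1$.

\smallskip
\noindent{\bf Case 1.} Let $k$ have characteristic $p>0$. Take
$$\Phi=(X_1^p+s^p\eta,\;X_2^p+t^p\eta),\qquad
\Theta=\begin{pmatrix}s'^p&t'^p\\-t^p&s^p\end{pmatrix}.$$
Since $s^p\Phi_2-t^p\Phi_1=\eta^p$, the pair $\Phi$ is punctual over $k[s,t]$. Let
$H(T)=\Theta\Phi=(\xi^p+\eta,\eta^p)$. The pair $(x^p+y,y^p)$ is straight: the shear
$y\mapsto y-x^p$ turns it into $(y,y^p-x^m)$, and the matrix with rows
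$(y^{p-1},-1)$ and $(1,0)$ takes this to $(x^m,y)$.

\smallskip
\noindent{\bf Case 2.} Let $k$ have characteristic zero. Let $u_1,u_2\in k^*$ be the
two roots of $\chi$. Put $\lambda_i=\lambda^*(u_i)$. By Lemma \ref{cubes},
\begin{equation}\label{two}
g+\lambda_i(f+2g)=\big(x-(3-u_i)y\big)^3\quad\mbox{when } z=2x-y/2\qquad(i=1,2).
\end{equation}
In particular $\lambda_1\neq\lambda_2$. We put
$$\delta=u_2-u_1,\qquad \mu=\lambda_2-\lambda_1,\qquad c=\delta^3/\mu,\qquad
v=u_1ss'+u_2tt'.$$
Note that $v-u_1=\delta tt'$ and $v-u_2=-\delta ss'$.

\smallskip
\noindent{\bf Step 1.} We construct a unimodular row $(u,w)$ over $\Lambda[T]$ with
\begin{equation}\label{row}
w(0)=\delta st,\quad w(1)=1,\quad u(0)\equiv v \bmod (st),\quad
\chi(u(0))\equiv0\bmod (st)^3 .
\end{equation}
Write ${\rm diag}(u_1,u_2)=\nu\alpha_0$ with $\nu\in k^*$ and
$\alpha_0\in SL_2(k)$. Choose $\alpha,\beta\in SL_2(k[T])$ such that
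$\alpha(0)=\alpha_0$, $\alpha(1)=1$, $\beta(0)=1$, and $\beta(1)$ takes the column
$(\nu,0)$ to $(0,1)$. Let $(u,w)$ be the first column of the invertible matrix
$$\nu\,\beta(T)\begin{pmatrix}s'&t'\\-t&s\end{pmatrix}\alpha(T)
\begin{pmatrix}s&-t'\\t&s'\end{pmatrix}.$$
This column is $(v,\delta st)$ at $T=0$ and $(0,1)$ at $T=1$. Now
$\chi(v)=-2\delta^2ss'tt'$, so $v$ is a root of $\chi$ modulo $(st)$. As $\chi$ is
separable, this root lifts to a root $v+\theta\delta st$ modulo $(st)^3$, with
$\theta\in\Lambda$. Replacing $u$ by $u+\theta w$, we get (\ref{row}).

\smallskip
\noindent{\bf Step 2.} We define $H$. The element $u$ is a unit modulo $w^3$. Choose
$a,b,\lambda,\kappa\in\Lambda[T]$ such that
\begin{gather*}
a\equiv a^*(u),\quad b\equiv b^*(u),\quad\lambda\equiv\lambda^*(u)\pmod{w^3},
\qquad \kappa\equiv\kappa^*(u)\pmod w,\\
a(0)=2,\quad b(0)=-1/2,\quad\kappa(0)=3-v,\qquad
a(1)=b(1)=\lambda(1)=\kappa(1)=0 .
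\end{gather*}
This is possible. Indeed, by (\ref{row}) and Lemma \ref{cubes}(ii), the conditions
on $a$ and $b$ at $T=0$ agree with the congruences modulo $(T,w^3)$, and the same
holds for $\kappa$ modulo $(T,w)$. Also, the ideal $(T-1)$ is comaximal with
$(Tw^3)$.

For the rest of the proof, $f$ and $g$ are evaluated at
$$x=w\xi+\kappa\eta,\qquad y=\eta,\qquad z=ax+by+w^4 .$$
Define
$$H_2=f+ag,\qquad H_1=c\,w^{-3}(g+\lambda H_2).$$
We must check that $H_1$ is a polynomial. Choose $\theta'\in\Lambda[T]$ with
$\kappa-\theta' w\equiv\kappa^*(u)$ modulo $w^3$. Then
$x-(\kappa-\theta' w)y=w(\xi+\theta'\eta)$. By Lemma \ref{cubes}(i), there is a
cubic form $F$ in two variables over $\Lambda[T]$ such that
$$g+\lambda H_2\equiv w^3(\xi+\theta'\eta)^3+w^3F(x,y)\pmod{w^4}.$$
Since $\Lambda[T]$ is a domain and $w\neq0$, we get $H_1\in\Lambda[T][X_1,X_2]$ and
\begin{equation}\label{modw}
H_1\equiv c(\xi+\theta'\eta)^3+cF(\kappa,1)\eta^3\pmod w .
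\end{equation}

Neither $H_1$ nor $H_2$ has a constant term. At a common zero of $H_1,H_2$ with
values in a field, we have $f=g=0$. By (\ref{base}), $\eta=0$ and $w\xi=0$. If
$w\neq0$ at that point, then $\xi=0$. If $w=0$, then (\ref{modw}) gives $\xi=0$.
Hence $H$ is punctual. Moreover $H(1)=(c\,g(\xi,\eta,1),f(\xi,\eta,1))$, which has
the required form by Lemma \ref{straight}.

\smallskip
\noindent{\bf Step 3.} We put $T=0$ throughout this step and find $\Phi$ and $\Theta$.
Here $w=\delta st$, $\;x=\delta st\xi+(3-v)\eta$ and $z=2x-y/2+w^4$. So
\begin{equation}\label{lin}
\begin{split}
x-(3-u_1)y&=\delta t(s\xi-t'\eta)=\delta tX_1,\\
x-(3-u_2)y&=\delta s(t\xi+s'\eta)=\delta sX_2 .
\end{split}
\end{equation}
In particular $x,y,z$ lie in $k[s,t][X_1,X_2]$: they do not involve $s'$ and $t'$.
Put $G_i=g+\lambda_i(f+2g)$. By (\ref{two}) and (\ref{lin}),
$$G_1=\delta^3t^3X_1^3+(st)^4F_1,\qquad G_2=\delta^3s^3X_2^3+(st)^4F_2,$$
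where $F_1,F_2\in k[s,t][X_1,X_2]$ have only terms of degrees $1$ and $2$ in
$X_1,X_2$. Define
$$\Phi_1=G_1/(\mu t^3),\qquad\Phi_2=G_2/(\mu s^3).$$
These are polynomials over $k[s,t]$. Where $st=0$, we have
$\Phi=(cX_1^3,cX_2^3)$. Where $st\neq0$, the equations $\Phi_1=\Phi_2=0$ give
$f=g=0$, and hence $X_1=X_2=0$ by (\ref{base}) and (\ref{lin}). Thus $\Phi$ is
punctual over $k[s,t]$.

Finally, $G_i=g+\lambda_iH_2$, so that
$$H_2=(G_2-G_1)/\mu=-t^3\Phi_1+s^3\Phi_2,\qquad
H_1=s^{-3}\Phi_1+c\,w^{-3}(\lambda-\lambda_1)H_2 .$$
Therefore $H(0)=\Theta\Phi$, where $\Theta\in SL_2(\Lambda_{st})$ has second row
$(-t^3,s^3)$. The part of $\Phi_i$ of degree $3$ in $X_1,X_2$ is $cX_i^3$. So the
part of $H_1$ of degree $3$ is $c(\Theta_{11}X_1^3+\Theta_{12}X_2^3)$. Since $H_1$
has coefficients in $\Lambda$, we conclude that $\Theta\in SL_2(\Lambda)$.
\end{proof}

\section{Patching and thickening}
The following lemma is a set-theoretic form of the substitution used in
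\cite[3.2]{dk}. The way denominators are cleared is that of Quillen \cite{q} and
Plumstead \cite{p}.

\begin{lemma}\label{patch} (Patching lemma)
Let $B$ be a ring, $Z\subset\Spec B$ a closed subset and $P$ a projective
$B$-module. Let $a,b\in B$ be comaximal. Suppose that
$$\psi_0:P_a\ra B_a,\qquad\psi_1:P_b\ra B_b,\qquad\Psi(T):P_{ab}[T]\ra B_{ab}[T]$$
are linear maps, the zero set of each being the inverse image of $Z$. Assume that
$\Psi(0)=(\psi_0)_b$ and $\Psi(1)=(\psi_1)_a$. Then there is a linear map
$\psi:P\ra B$ with $V(\psi)=Z$.
\end{lemma}

\begin{proof}
Write $\Psi(T)=\psi_0+T\Psi_0(T)=\psi_1+(1-T)\Psi_1(T)$ in $P^*_{ab}[T]$. Choose $r$
such that $b^r\Psi_0$ comes from $P^*_a[T]$ and $a^r\Psi_1$ comes from $P^*_b[T]$.
Choose $\tau\in b^{r+1}B$ with $1-\tau\in a^{r+1}B$. Then $\Psi(\tau)$ is the
localization of an element of $\psi_0+bP^*_a$, and also of an element of
$\psi_1+aP^*_b$. These two elements patch to give $\psi\in P^*$.

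The map $\psi$ agrees with $\psi_0$ modulo $b$, with $\psi_1$ modulo $a$, and with
$\Psi(\tau)$ over $B_{ab}$. So $V(\psi)$ and $Z$ have the same intersection with each
of $V(b)$, $V(a)$ and $\Spec B_{ab}$. These sets cover $\Spec B$.
\end{proof}

We recall Ferrand's construction in the form that suits us. Let $P=M\oplus Q$, where
$M$ has rank one, and let $\varphi:P\ra B$ be linear. For $r\geq1$, the map
\begin{equation}\label{ferrand}
(\varphi|_M)^{\otimes r}\oplus\varphi|_Q\;:\;M^r\oplus Q\ra B
\end{equation}
has the same zero set as $\varphi$.

For the rest of this section, $B$ is a $k$-algebra which is complete with respect to
an ideal $\mathfrak r$, and $R=B/\mathfrak r$ is a reduced affine $k$-algebra of
dimension at most $2$. A bar denotes reduction modulo $\mathfrak r$. Every maximal
ideal of $B$ contains $\mathfrak r$. Projective $R$-modules and maps between them lift
to $B$, and lifts of surjections or isomorphisms are again such.

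\begin{proposition}\label{thick} (Thickening principle)
Let $P$ be a projective $B$-module of rank $n\geq2$ and let $\varphi:P\ra B$ be
linear. Let $M$ be a projective $B$-module of rank one and $\fa\subset R$ a good
ideal. Suppose that $\fa\ol M$ is a quotient of $\ol P$ and also of a projective
$R$-module of rank $2$. Then there exist a projective $B$-module $P'$ of rank $n$ and
a linear map $\varphi':P'\ra B$ such that $V(\varphi')=V(\varphi)$ and
$$[\ol{P'}]=[\ol P]+[\ol M^m]-[\ol M]-(m-1)[R/\fa]\quad\mbox{in } K_0(R).$$
\end{proposition}

\begin{proof}
If $\fa=R$, we use (\ref{ferrand}) with $r=m$. So let $\fa\neq R$, and let $S$ be the
finite set of maximal ideals of $B$ which correspond to the points of $V(\fa)$.

\smallskip
\noindent{\bf Step 1.} We choose local bases. The surjection $\ol P\sur\fa\ol M$
factors through a surjection $\ol E\sur\fa\ol M$, where $E$ is a projective $B$-module
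of rank $2$. Lift the maps $\ol P\ra\ol E\ra\ol M$ to $B$, and denote the lifts of the
first map and of the composite so obtained by $\pi:P\ra E$ and $\sigma:P\ra M$. At a
point of $S$ the ideal $\fa$ needs two generators, so $\pi$ is surjective there by
Nakayama's lemma. At every maximal ideal outside $S$, the map $\sigma$ is surjective.

Over the semilocal ring of $B$ at $S$, the map $\pi$ splits and $E$, $M$, $\ker\pi$
are free. Hence there exist an element $a\in B$ lying in no member of $S$, a basis
$e_1,\cdots,e_n$ of $P_a$, a basis $e$ of $M_a$, and $s,t\in B_a$, such that
$$\sigma(e_1)=se,\qquad\sigma(e_2)=te,\qquad\sigma(e_i)=0\quad(i\geq3).$$
Write $\sigma(P)=\mathfrak bM$. No maximal ideal contains both $\mathfrak b$ and $a$,
so we can choose $b\in\mathfrak b$ comaximal with $a$. Then $\sigma_b$ is surjective.
Let $Q$ be its kernel and $\iota:M_b\ra P_b$ a section. Over $B_{ab}$ we have
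$$\iota(e)=s'e_1+t'e_2+e_0,\qquad ss'+tt'=1,$$
where $e_0$ lies in the span of $e_3,\cdots,e_n$. We thus get homomorphisms
$k[s,t]\ra B_a$ and $\Lambda\ra B_{ab}$, through which we use $\Phi$, $H$ and $\Theta$
from Theorem \ref{homotopy}.

\smallskip
\noindent{\bf Step 2.} We construct $P'$ and $\varphi'$. Let $P_0$ be a free
$B_a$-module with basis $e'_1,\cdots,e'_n$, and let $P_1=M_b^m\oplus Q$. Then
$(P_1)_a$ has the basis
\begin{equation}\label{basis}
e^{\otimes m},\quad se_2-te_1,\quad e_3,\ \cdots,\ e_n .
\end{equation}
Let $P'$ be obtained by patching $P_1$ and $P_0$ along the isomorphism
$(P_1)_a\simeq(P_0)_b$ which sends this basis to
\begin{equation}\label{basis2}
\Theta_{11}e'_1+\Theta_{12}e'_2,\quad s^qe'_2-t^qe'_1,\quad e'_3,\ \cdots,\ e'_n .
\end{equation}

Put $x_i=\varphi(e_i)$ for $0\leq i\leq n$. Let $\psi_0:P_0\ra B_a$ send
$e'_1,\cdots,e'_n$ to
$$\Phi_1(x_1,x_2),\quad\Phi_2(x_1,x_2),\quad x_3,\ \cdots,\ x_n .$$
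Let $\psi_1=(\varphi\iota)^{\otimes m}\oplus\varphi|_Q:P_1\ra B_b$. Let $\Psi(T)$ send
the basis (\ref{basis}) to $H_1,H_2,x_3,\cdots,x_n$, where $H(T)$ is evaluated at
$$X_1=x_1+Tsx_0,\qquad X_2=x_2+Ttx_0 .$$
Since $x_0\in(x_3,\cdots,x_n)$ and the pairs $\Phi$ and $H$ are punctual, the zero set
of each of $\psi_0,\psi_1,\Psi$ is the inverse image of $V(\varphi)$.

The equation $H(0)=\Theta\Phi$ says that $\Psi(0)=\psi_0$ on $P'_{ab}$. At $T=1$ we
have $\xi=s'x_1+t'x_2+x_0=\varphi\iota(e)$ and $\eta=\varphi(se_2-te_1)$. So the
equation $H(1)=(\xi^m,\eta)$ says that $\Psi(1)=\psi_1$ on $P'_{ab}$. Lemma
\ref{patch} now gives $\varphi':P'\ra B$ with $V(\varphi')=V(\varphi)$.

\smallskip
\noindent{\bf Step 3.} We compute the class of $\ol{P'}$. Consider the projection
$P_1\ra M_b^m$, and the map $P_0\ra M_a^m$ given in our bases by the row
$(s^q,t^q,0,\cdots,0)$. As $\Theta_{11}s^q+\Theta_{12}t^q=\det\Theta=1$, they patch to
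a map $\sigma':P'\ra M^m$.

At each maximal ideal of $R_a$, the pair $s,t$ is either unimodular or a regular
sequence, and the same holds for $s^q,t^q$. Therefore, over $R_a$, the last $n-1$
elements of (\ref{basis}) form a basis of $\ker\ol\sigma$, and the last $n-1$ elements
of (\ref{basis2}) form a basis of $\ker\ol{\sigma'}$. Over $R_b$, both kernels are
$\ol Q$. By the definition of $P'$, these two identifications agree over $R_{ab}$.
Hence $\ker\ol\sigma\simeq\ker\ol{\sigma'}$. Call this projective module $W$.

The cokernels of $\ol\sigma$ and $\ol{\sigma'}$ are supported on $V(\fa)$. At
$\fm\in V(\fa)$ they are $R_\fm/(s,t)$ and $R_\fm/(s^q,t^q)$, and the length of the
second is $q^2=m$ times that of the first. Thus
$$[\ol P]=[W]+[\ol M]-[R/\fa],\qquad[\ol{P'}]=[W]+[\ol M^m]-m[R/\fa].$$
Subtracting, we get the formula.
\end{proof}

\section{Main Theorem}
We first prove the two-dimensional analogue of the Ferrand--Szpiro theorem. It holds
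in any affine algebra.

\begin{theorem}\label{free}
Let $A$ be an affine $k$-algebra and let $I\subset A$ be a local complete intersection
ideal of height $n\geq2$ with $\dim A/I\leq2$. If $n=2$, assume that
$[I/I^2]=1+[\wedge^2(I/I^2)]$ in $K_0(A/I)$. Then there is a local complete
intersection ideal $J\subset I$ of height $n$ such that $\sqrt J=\sqrt I$ and $J/J^2$
is a free $A/J$-module.
\end{theorem}

\begin{proof}
Let $B$ be the $I$-adic completion of $A$, let $\mathfrak r=\sqrt{IB}$, and let
$R=B/\mathfrak r=A/\sqrt I$. We are in the situation of Section 4. Lift $I/I^2$ to a
projective $B$-module $P$ of rank $n$. The surjection $P\sur IB/I^2B$ lifts to a map
$P\ra IB$, which is surjective by Nakayama's lemma.

Call a projective $B$-module of rank $n$ \emph{admissible} if it has a linear form
whose zero set is $V(IB)$. Thus $P$ is admissible. Both the construction
(\ref{ferrand}) and Proposition \ref{thick} lead from admissible modules to admissible
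modules. We claim that $B^n$ is admissible. Put $L=\det P$.

\smallskip
\noindent{\bf Case 1.} Let $n\geq3$. By Theorem \ref{stable}(i) applied to
$\ol P\otimes\ol L$, the module $P$ has a direct summand isomorphic to $L^{-1}$. Applying
(\ref{ferrand}) to it with $r=2$, we get an admissible module $P_1$ with trivial
determinant.

The integer $m-1$ is $8$ in characteristic zero and $p^2-1$ in characteristic $p$, so
it is invertible in $k$. By Lemma \ref{cycles}(ii), there is a projective $R$-module
$E$ of rank $2$ with trivial determinant such that
$$[\ol{P_1}]-n=(m-1)(2-[E]).$$
By Lemma \ref{cycles}(i), $E$ maps onto a good ideal $\fa$ with $[R/\fa]=2-[E]$. The
ring $R/\fa$ is Artinian, so $\fa/\fa^2$ is generated by two elements and is a quotient
of $\ol{P_1}$. As $n>\dim R$, Lemma \ref{moving} (with $K=R$) gives a surjection
$\ol{P_1}\sur\fa$. Proposition \ref{thick}, with $M=B$, now yields an admissible
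module $P'$ with
$$[\ol{P'}]=[\ol{P_1}]-(m-1)[R/\fa]=n .$$

\noindent{\bf Case 2.} Let $n=2$. By the hypothesis and Theorem \ref{stable}(ii), we have
$\ol P\simeq\ol L\oplus R$, and so $P\simeq L\oplus B$. By (\ref{ferrand}), the module
$P_1=L^{m-1}\oplus B$ is admissible. Put $M=L^{-1}$ and $\ell=[\ol L]$. By Lemma
\ref{cycles}(i), there is a surjection $\ol{P_1}\sur\fa\ol M$ with $\fa$ good, and
$$[R/\fa]=\ell^{-1}+\ell^m-[\ol{P_1}]=\ell^{-1}(\ell-1)(\ell^m-1)=m(\ell-1)^2 .$$
The last equality holds because $(\ell-1)^3=0$, by Lemma \ref{cycles}(iii). For the
same reason,
$$\ell^m+\ell^{-m}-2=\ell^{-m}(\ell^m-1)^2=m^2(\ell-1)^2 .$$
Therefore Proposition \ref{thick} yields an admissible module $P'$ with
$$[\ol{P'}]=[\ol{P_1}]+\ell^{-m}-\ell^{-1}-(m-1)[R/\fa]
=\ell^m+\ell^{-m}-m[R/\fa]=2 .$$

In both cases $\ol{P'}$ is free by Theorem \ref{stable}(ii). Hence $P'$ is free, and the
claim follows.

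We now have an ideal $J'\subset B$, generated by $n$ elements, with
$\sqrt{J'}=\sqrt{IB}$. Raising the generators to a power, we may assume that
$I^rB\subset J'\subset IB$ for some $r$. Let $J$ be the inverse image of $J'$ in $A$.
Since $A/I^{2r}=B/I^{2r}B$, we get $I^r\subset J\subset I$ and $J/J^2\simeq J'/J'^2$.
So $J/J^2$ is generated by $n$ elements. At each prime containing it, $J$ is generated
by $n$ elements and has the same grade $n$ as $I$, hence is generated by a regular
sequence. Thus $J/J^2$ is projective of rank $n$. Being generated by $n$ elements, it
is free.
\end{proof}

Combining this with Theorem \ref{bor}, we get the following.

\begin{corollary}\label{section}
Let $A$ and $I$ be as in Theorem \ref{free}. Then some projective $A$-module of rank
$n$ maps onto an ideal with the same radical as $I$.
\end{corollary}

We can now answer Question \ref{open} for surfaces.

\begin{theorem}\label{main}
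Let $k$ be an algebraically closed field, $A=k[X_1,\cdots,X_N]$, and let $I\subset A$
be a local complete intersection ideal of height $n=N-2$. Then there exist
$f_1,\cdots,f_n\in A$ such that $\sqrt I=\sqrt{(f_1,\cdots,f_n)}$.
\end{theorem}

\begin{proof}
If $n=0$, then $I=0$, and if $n=1$, then $I$ is principal. So let $n\geq2$.

We check the extra hypothesis of Theorem \ref{free} when $n=2$. Take a finite free
resolution of $A/I$ over $A$. The alternating sum of its ranks is zero. On tensoring
with $A/I$, we get a complex of free modules whose homology modules
${\rm Tor}_i^A(A/I,A/I)\simeq\wedge^i(I/I^2)$ are projective over $A/I$. Hence
$1-[I/I^2]+[\wedge^2(I/I^2)]=0$ in $K_0(A/I)$, as required.

Thus Corollary \ref{section} applies for every $n\geq2$. The projective module which
it provides is free, by the Quillen--Suslin theorem \cite{q,su1}.
\end{proof}

\begin{remark}
Our argument does not decide Question \ref{open} in dimension at least $3$, or for
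surfaces over an arbitrary field. The dimension matters because the zero set of
$\sigma$ must have a neighbourhood on which the modules are free, and because the
determinant and a zero cycle must account for the whole class in $K_0$. The hypothesis
on $k$ is needed for Theorem \ref{stable}(ii) and Lemma \ref{cycles}(ii), and is also
used to extract roots in Section 3.
\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{ba} H. Bass, $K$-theory and stable algebra, Publ. Math. IH\'ES 22 (1964), 5--60.

\bibitem{brs} S. M. Bhatwadekar and Raja Sridharan, The Euler class group of a
Noetherian ring, Compositio Math. 122 (2000), 183--222.

\bibitem{bms} S. Bloch, M. P. Murthy and L. Szpiro, Zero cycles and the number of
generators of an ideal, M\'em. Soc. Math. France 38 (1989), 51--74.

\bibitem{bo} M. Boraty\'nski, A note on set-theoretic complete intersection ideals,
J. Algebra 54 (1978), 1--5.

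\bibitem{cn} R. C. Cowsik and M. V. Nori, Affine curves in characteristic $p$ are set
theoretic complete intersections, Invent. Math. 45 (1978), 111--114.

\bibitem{d} M. K. Das, On a conjecture of Murthy, Adv. Math. 331 (2018), 326--338.

\bibitem{dk} M. K. Das and M. K. Keshari, A question of Nori: Further studies and
applications, arXiv preprint, August 2014.

\bibitem{f} D. Ferrand, Courbes gauches et fibr\'es de rang 2, C. R. Acad. Sci. Paris
281 (1975), A345--A347.

\bibitem{gh} P. Griffiths and J. Harris, Principles of Algebraic Geometry, Wiley, 1978.

\bibitem{ku} E. Kunz, Residues and Duality for Projective Algebraic Varieties,
University Lecture Series 47, Amer. Math. Soc., 2008.

\bibitem{l1} G. Lyubeznik, The number of equations needed to define an algebraic set,
Bull. Amer. Math. Soc. 19 (1988), 273--276.

\bibitem{l2} G. Lyubeznik, The number of defining equations of affine algebraic sets,
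Amer. J. Math. 114 (1992), 413--463.

\bibitem{mz} L. Mandal and Md. Ali Zinna, On set-theoretic complete intersections for
smooth curves in three-dimensional affine schemes, arXiv:2511.07589.

\bibitem{mrs} S. Mandal and Raja Sridharan, Euler classes and complete intersections,
J. Math. Kyoto Univ. 36 (1996), 453--470.

\bibitem{mk} N. Mohan Kumar, On two conjectures about polynomial rings, Invent. Math.
46 (1978), 225--236.

\bibitem{mu1} M. P. Murthy, Complete intersections, in: Conference on Commutative
Algebra 1975, Queen's Papers in Pure and Appl. Math. 42, 196--211.

\bibitem{mu2} M. P. Murthy, Zero cycles and projective modules, Ann. of Math. 140
(1994), 405--434.

\bibitem{ms} M. P. Murthy and R. G. Swan, Vector bundles over affine surfaces, Invent.
Math. 36 (1976), 125--165.

\bibitem{p} B. Plumstead, The conjectures of Eisenbud and Evans, Amer. J. Math. 105
(1983), 1417--1433.

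\bibitem{q} D. Quillen, Projective modules over polynomial rings, Invent. Math. 36
(1976), 167--171.

\bibitem{se} J.-P. Serre, Modules projectifs et espaces fibr\'es \`a fibre vectorielle,
S\'eminaire Dubreil--Pisot 1957/58, Expos\'e 23.

\bibitem{su1} A. A. Suslin, Projective modules over a polynomial ring are free, Soviet
Math. Dokl. 17 (1976), 1160--1164.

\bibitem{su2} A. A. Suslin, A cancellation theorem for projective modules over algebras,
Soviet Math. Dokl. 18 (1977), 1281--1284.

\bibitem{sz} L. Szpiro, Lectures on Equations Defining Space Curves, Tata Institute of
Fundamental Research, Bombay, 1979.

\end{thebibliography}

\end{document}
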